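\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem*{ML}{Main Lemma}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\CT}{CT}

\title{Sharp non-squeezing theorems for polydisks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a polydisk with areas $a_1\le\dots\le a_n$ embeds
symplectically in a polydisk with areas $b_1\le\dots\le b_n$, then
$b_k\ge\min(a_k,2a_1)$ for every $k$. This solves the polydisk embedding
problem in every dimension when $a_n\le 2a_1$, and it proves a conjecture
of Schlenk. The constant $2$ is optimal. In the same range, we find the
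optimal size of a ball into which a six-dimensional polydisk embeds.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the exact form of the symplectic embedding problem for
polydisks. Guth \cite{Gu} showed that, up to a dimensional constant, only
the smallest factor and the volume matter. We show that once the constants
are taken into account, every factor gives an obstruction of its own. For
polydisks that are not too eccentric, these obstructions settle the problem.

We measure disks by area. Let $D(a)\subset\C$ be the open disk of area $a$,
with $D(\infty)=\C$. Let $P(a)=D(a_1)\times\dots\times D(a_n)$, with the
standard symplectic form. Unless we say otherwise, the areas are listed in
increasing order. All embeddings are symplectic.

\begin{theorem}\label{main}
If $P(a)$ embeds in $P(b)$, then
$$b_k\ge\min(a_k,2a_1)\qquad\text{for every }k=1,\dots,n.$$
\end{theorem}

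The case $k=1$ is Gromov's non-squeezing theorem \cite{Gr}. Since infinite
factors are allowed, the theorem also covers stabilized embeddings. It
identifies the polydisks for which no embedding does better than inclusion.

\begin{cor}\label{rigid}
Let $P(a)$ be a bounded polydisk. If $a_n\le2a_1$, then $P(a)$ embeds in
$P(b)$ if and only if $a_k\le b_k$ for every $k$. If $a_n>2a_1$, then
$P(a)$ embeds in some $P(b)$ violating one of these inequalities.
\end{cor}

The first statement is the new one; the second comes from symplectic
folding. For ellipsoids, rigidity in this range is detected by the
Ekeland--Hofer capacities \cite{EH,S}. The Ekeland--Hofer capacities of a
polydisk are $a_1,2a_1,3a_1,\dots$, so they do not see the other factors.
Schlenk \cite{S} conjectured that for $1\le a\le2$ the polydisk
$P(1,\dots,1,a)$ nevertheless does not embed in a cube $P(b,\dots,b)$ with
$b<a$. This is a special case of Corollary \ref{rigid}.

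Hutchings \cite{Hu} proved Schlenk's conjecture in dimension four, using
embedded contact homology. Hind and Kerman \cite{HK} found that the factor
$2$ is the sharp threshold for Guth's embedding of $P(1,S,S)$ when $S$ is
large. Irvine \cite{I} and Siegel \cite{Si} treated stabilizations of
four-dimensional polydisks. In particular, using symplectic field theory,
Siegel showed that an embedding of $P(1,a)\times\C^N$ in
$P(b,b)\times\C^N$ forces $b\ge\min(a,2)$. These results all concern
$k=2$. To our knowledge Theorem \ref{main} is new for every $k\ge3$.

\vskip5pt
{\bf Intermediate capacities}
\vskip5pt

Hofer \cite{Ho} asked, for $1<k<n$, whether some capacity is finite on
cylinders with $k$ bounded factors and infinite on cylinders with $k-1$
bounded factors. Guth's theorem rules this out for reasonably continuous
capacities. One can still ask how far apart the two values can be. Define
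$$c_k(X)=\inf\{b:\ X\text{ embeds in }D(b)^k\times\C^{n-k}\}.$$
This function is monotone under embeddings, and it scales like an area.

\begin{cor}\label{cap}
Let $P(a)$ be bounded, let $1<k<n$, and suppose that $a_{k-1}\le2a_1$. Then
$c_k(P(a))=\min(a_k,2a_1)$.
\end{cor}

Thus $c_k$ equals $1$ on $D(1)^k\times\C^{n-k}$, and it equals $2$ on
$D(1)^{k-1}\times D(S)^{n-k+1}$ for all $S\ge2$. By the definition of
$c_k$, no monotone function that scales like an area can have a larger
ratio. So for these cylinders the largest possible gap in Hofer's question
is exactly $2$, for every intermediate $k$.

We do not solve the embedding problem for all polydisks. For instance, we
do not know whether $c_3(P(1,S,S,S))=2$ when $S$ is large.

\vskip5pt
{\bf Polydisks in balls}
\vskip5pt

The same method applies to the ball $B^{2n}(c)=\{\pi|z|^2<c\}$.

\begin{theorem}\label{ball}
If $P(a)$ embeds in $B^{2n}(c)$, then $c\ge(n-1)a_1+\min(a_n,2a_1)$. If
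$n=3$, then $P(a)$ embeds in $B^6(c)$ for every $c>2a_1+a_3$. In
particular, if $n=3$ and $a_3\le2a_1$, then the infimum of the possible
values of $c$ is $2a_1+a_3$.
\end{theorem}

For $n=2$ the lower bound is due to Hind and Lisi \cite{HL} and Hutchings
\cite{Hu}, and it says that inclusion is optimal when $a_2\le2a_1$. In
dimension six the answer has a different form. It does not depend on
$a_2$, and it beats the inclusion whenever $a_2>a_1$.

\vskip5pt
{\bf Outline}
\vskip5pt

If Theorem \ref{main} failed, a product torus in $P(a)$ would become a
monotone Lagrangian torus $L$ in a product of $k$ spheres and an aspherical
factor. The holomorphic disks of least area on $L$ are counted by a Laurent
polynomial $W$, with one variable for each factor of $P(a)$. A long factor
of $P(a)$ prevents its variable from appearing with a negative exponent.
The main lemma says that at least $k$ variables must appear with a negative
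exponent.

We prove the main lemma in Section 2. We compute the constant terms of all
the powers of $W$, and we observe that these numbers cannot come from a
Laurent polynomial with too few variables. The reason is that their
generating function has too large a Jordan block in its monodromy. In
Section 3 we deduce the results above. The appendix contains the monodromy
argument.

Several ingredients have earlier sources. Tonkonog \cite{T} computed the
constant terms for monotone tori in closed monotone manifolds. His
hypotheses exclude our aspherical factor, so we give a direct proof of the
formula we need. We quote his theorem only for the lower bound in Theorem
\ref{ball}. Harder and Kramer-Miller \cite{HKM} used monodromy to bound
the number of variables in a diagonal of a rational function, and Lemma
\ref{vars} is a variant of their result. The link between disk counts and
Lagrangian flux in Lemma \ref{flux} comes from \cite{EGM,STV}. Faisal
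\cite{F} has also used a monotone product torus and its disk potential to
obstruct stabilized embeddings.

\section{The main lemma}

Fix $1\le k\le n$, $b<2$ and $R<\infty$. Let $M$ be the product of $k$
spheres of area $2$ and $n-k$ two-dimensional tori of area $2R$. We regard
$$U=D(b)^k\times D(R)^{n-k}$$
as an open subset of $M$. The classes $S_1,\dots,S_k$ of the sphere factors
generate $\pi_2(M)$, and $\omega(S_i)=c_1(S_i)=2$.

Let $L\subset U$ be a Lagrangian torus. We assume that $L$ is
\emph{monotone}, by which we mean that the area of every disk in $M$ with
boundary on $L$ is half its Maslov index. Since $L$ is orientable, these
areas are integers. Fix an orientation of $L$, a spin structure, and a
basis of $H_1(L;\Z)$.

Because $U$ is contractible, the class $\beta\in H_2(M,L)$ of a disk is the
sum of a class $\sum d_iS_i$ and the class of a disk in $U$. So $\beta$ is
determined by $d=d(\beta)\in\Z^k$ and by its boundary $v=v(\beta)\in\Z^n$.
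We attach to $\beta$ the monomial
$$z^\beta=q_1^{d_1}\cdots q_k^{d_k}\,x_1^{v_1}\cdots x_n^{v_n}.$$

We use the standard compactness, transversality, gluing and orientation
theory for disks on a monotone Lagrangian; see \cite{BC} and
\cite[Chapter 8]{FOOO}. Let $J$ be a generic tame almost complex structure.
A non-constant holomorphic disk has area at least $1$, and a non-constant
sphere has area at least $2$. So disks of area $1$ cannot bubble, and by
\cite{La} they are simple. For a class $\beta$ of area $1$, the
unparametrized disks therefore form a closed oriented manifold $\cM(\beta)$
of dimension $n-1$. Their boundaries form a circle bundle $E(\beta)$ over
$\cM(\beta)$. Let $m_\beta$ be the degree of the evaluation map
$E(\beta)\to L$. It does not depend on $J$, and it vanishes for all but
finitely many $\beta$. The \emph{disk potential} of $L$ is
$$W=\sum_{\omega(\beta)=1}m_\beta z^\beta .$$

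\begin{ML}
For at least $k$ of the indices $j\in\{1,\dots,n\}$, there is a class
$\beta$ with $m_\beta\ne0$ and $v_j(\beta)<0$.
\end{ML}

We begin with two identities satisfied by $W$. For $f\in H^1(L;\Z)$, let
$\partial_f$ be the derivation with $\partial_f(q^dx^v)=f(v)\,q^dx^v$.

\begin{lemma}\label{ident}
Fix $i\le k$ and let $\cD=q_i\,\partial/\partial q_i$. There are a sign
$\epsilon$ and classes $f_\beta\in H^1(L;\Z)$, indexed by the classes
$\beta$ of area $1$ and almost all zero, with the following properties. The
vector field $\xi=\sum z^\beta\partial_{f_\beta}$ satisfies
\begin{equation}\label{first}
(\cD W)^2+\xi W=\epsilon q_i,
\end{equation}
and for each $\beta$,
\begin{equation}\label{second}
f_\beta(v(\beta))=-d_i(\beta)^2\,m_\beta .
\end{equation}
\end{lemma}

Equation (\ref{first}) is the familiar fact that relations in quantum
cohomology hold modulo the derivatives of $W$; compare \cite{A,BC}.
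Equation (\ref{second}) gives the divergence of $\xi$, and we will need
both.

\proof Choose two points of the $i$th sphere outside the closure of $D(b)$.
Let $Y$ and $Y'$ be their preimages in $M$. These submanifolds have
codimension two, they are disjoint from each other and from $L$, and
$\beta\cdot Y=\beta\cdot Y'=d_i(\beta)$. We may perturb them slightly.

Let $\Delta$ be the closed unit disk. For a class $\beta$, let $\cN(\beta)$
be the space of pairs $(r,u)$, where $0<r<1$ and
$u:(\Delta,\partial\Delta)\to(M,L)$ is a holomorphic map in class $\beta$
with
$$u(0)\in Y,\qquad u(r)\in Y'.$$
Define $e:\cN(\beta)\to L$ by $e(r,u)=u(1)$.

The domains, marked at $0$, $r$ and $1$, are stable, and they form a family
that extends over $r\in[0,1]$. At $r=0$ the two interior points lie on a
sphere attached to the disk. At $r=1$ there are two disks, each carrying
one interior point. To get transversality, we let the almost complex
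structure depend generically on the point of this compactified family of
domains, keeping it equal to $J$ along their boundaries. Then $\cN(\beta)$
is an oriented manifold of dimension $n+2\omega(\beta)-3$.

\vskip3pt
{\it Classes of area 1.} If $\omega(\beta)=1$, then $\cN(\beta)$ is compact.
Indeed, a limit with $r\to0$ would contain a non-constant sphere, because
$Y\cap Y'$ is empty. A limit with $r\to1$ would contain two non-constant
disks, because $Y$ and $Y'$ miss $L$. There is not enough area for either,
or for any other bubbling. So $e$ defines a class in $H_{n-1}(L)$, which by
the same argument is independent of the choices. Let $f_\beta$ be its
Poincar\'e dual, up to an overall sign that we fix below. Thus $f_\beta(v)$
is the intersection number of $e$ with a loop in class $v$. By Gromov
compactness, almost all $f_\beta$ vanish.

To compute $f_\beta(v(\beta))$, we may use the domain-independent structure
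$J$, with $Y$ and $Y'$ in general position. Any ordered pair of distinct
interior points of a disk is $(0,r)$ for a unique parametrization and a
unique $r$. So the fiber of the forgetful map $\cN(\beta)\to\cM(\beta)$
over a generic disk consists of the pairs made of one intersection point
with $Y$ and one with $Y'$. This map has degree $\pm d_i^2$. The map
$\cN(\beta)\times\partial\Delta\to E(\beta)$ that covers it has the same
degree. Hence
$$\cN(\beta)\times\partial\Delta\to L,\qquad (r,u,\zeta)\mapsto u(\zeta)$$
has degree $\pm d_i^2m_\beta$.

Now identify $L$ with $\R^n/\Z^n$, and let $\gamma$ be a linear loop in
class $v(\beta)$. A map to a torus is determined up to homotopy by its
effect on first homology. So the last map is homotopic to
$(r,u,\zeta)\mapsto e(r,u)+\gamma(\zeta)$. Up to sign, the degree of this
map is the intersection number of $e$ with $\gamma$. We conclude that
\begin{equation}\label{sigma}
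f_\beta(v(\beta))=\sigma\,d_i(\beta)^2m_\beta,
\end{equation}
where the sign $\sigma$ comes from orientation conventions and depends only
on $n$.

\vskip3pt
{\it Classes of area 2.} Fix a generic point $p\in L$. If $\alpha$ has area
$2$, then $e^{-1}(p)\subset\cN(\alpha)$ is a one-dimensional manifold. We
list its ends, and we count each end with the weight $z^\alpha$.

(i) Suppose that a limit contains a non-constant sphere. The sphere takes
all the area, so the rest of the limit is constant and equal to $p$. Since
$p\notin Y\cup Y'$, both interior marked points split off with the sphere,
and $r\to0$. These ends are counted by the Gromov--Witten invariant of
spheres of area $2$ through $Y$, $Y'$ and a point. Computing with the
product complex structure, this invariant is $1$ in the class $S_i$ and $0$
in every other class. The contribution is $\pm q_i$. In the remaining cases
there is no sphere, so $r$ stays away from $0$.

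(ii) Suppose that $r\to1$. The limit consists of two disks $u$ and $u'$.
Both are non-constant, so their classes $\beta$ and $\beta'$ have area $1$.
They satisfy
$$u(0)\in Y,\qquad u'(0)\in Y',\qquad u(1)=u'(-1),\qquad u'(1)=p.$$
Counted with signs, there are $d_i(\beta')m_{\beta'}$ choices for $u'$. For
each of them there are $d_i(\beta)m_\beta$ choices for $u$. The
contribution is $\pm(\cD W)^2$.

(iii) Suppose that $r$ converges in $(0,1)$. The main component is
non-constant, since it meets both $Y$ and $L$. So it lies in some
$\cN(\beta)$ with $\omega(\beta)=1$, and there is one $J$-holomorphic disk
bubble, whose class $\beta'$ has area $1$. As $\cN(\beta)$ has dimension
$n-1$, its image under $e$ misses $p$. Therefore the bubble is attached at
$1$ and carries the boundary marked point. The boundaries of the disks
through $p$ in class $\beta'$ form a cycle in the class
$m_{\beta'}v(\beta')$, and we are counting the intersections of this cycle
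with $e(\cN(\beta))$. The contribution is
$$\pm\sum_{\beta,\beta'}f_\beta(v(\beta'))\,m_{\beta'}\,z^{\beta+\beta'}
=\pm\xi W.$$

All these configurations are regular, and by gluing each is exactly one
end. The sign that compares the orientation of a broken configuration with
the boundary orientation depends only on its type, on $n$, and on the
Maslov indices of the pieces. So each of the three contributions carries a
single overall sign, depending only on $n$. The signed number of ends is
zero. We fix the overall sign of the $f_\beta$ so that this identity reads
(\ref{first}).

\vskip3pt
{\it The sign $\sigma$.} Since $\sigma$ depends only on $n$, we can find it
from one example. Take $b,R>1$, and let $L$ be the product of circles
enclosing area $1$. For the product complex structure, the disks of area
$1$ are the $2k$ families of hemispheres and the $n-k$ families of disks in
the torus factors. They are regular, and each has $m_\beta=\pm1$ \cite{CO}.
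Only one family meets $Y$. Its class $\beta_0$ has $d_i=1$, and $f_\beta=0$
for $\beta\ne\beta_0$. The coefficient of $z^{2\beta_0}$ in (\ref{first})
gives
$$0=m_{\beta_0}^2+f_{\beta_0}(v(\beta_0))\,m_{\beta_0}=1+\sigma .$$
So $\sigma=-1$, and (\ref{sigma}) is (\ref{second}). \endproof

These identities determine the constant terms of the powers of $W$. Write
$\CT_x$ for the constant term in $x_1,\dots,x_n$, which is a Laurent
polynomial in $q$. Write $|d|=d_1+\dots+d_k$.

\begin{lemma}\label{period}
After changing the signs of some of the $q_i$, we have for all $\ell\ge0$
$$\CT_x(W^{2\ell})=\sum_{d\ge0,\ |d|=\ell}
\frac{(2\ell)!}{(d_1!\cdots d_k!)^2}\,q^d .$$
\end{lemma}

\proof Consider the formal power series $\Phi=\CT_x e^{tW}$. Fix $i$, and
use the notation of Lemma \ref{ident}. For any Laurent polynomial $g$, the
expression $\partial_{f_\beta}(z^\beta g)$ has no constant term. Summing
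over $\beta$ and using (\ref{second}), we get
$$\CT_x(\xi g)=-\CT_x\Big(g\sum_\beta f_\beta(v(\beta))z^\beta\Big)
=\CT_x(g\,\cD^2W).$$
We apply this to $g=e^{tW}$, and then we use (\ref{first}):
\begin{align*}
\cD^2\Phi&=\CT_x\big[(t\,\cD^2W+t^2(\cD W)^2)e^{tW}\big]\\
&=t^2\CT_x\big[(\xi W+(\cD W)^2)e^{tW}\big]=\epsilon q_it^2\Phi .
\end{align*}
Replacing $q_i$ by $\epsilon q_i$, we may assume that $\epsilon=1$ for
every $i$.

A sum of $m$ classes of area $1$ with zero total boundary is a class
$\sum d_iS_i$ with $2|d|=m$. So $\Phi=\sum C_d\,q^dt^{2|d|}$, where
$|d|\ge0$. Among the $d$ with $|d|=0$, only $C_0=1$ is non-zero. The
differential equations say that $d_i^2C_d=C_{d-e_i}$, where $e_i$ is the
$i$th basis vector. By induction on $|d|$, we get $C_d=0$ if some $d_i$ is
negative, and $C_d=(d_1!\cdots d_k!)^{-2}$ otherwise. \endproof

The last ingredient is purely algebraic. We prove it in the appendix.

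\begin{lemma}\label{vars}
Let $N\ge1$, and let $V$ be a complex Laurent polynomial in $r$ variables.
Suppose that the constant term of $V^\ell$ is
$((N+1)\ell)!/(\ell!)^{N+1}$ for every $\ell\ge0$. Then $r\ge N$.
\end{lemma}

\vskip3pt
{\it Proof of the main lemma.} Suppose that exactly $r$ of the variables
$x_j$ appear in $W$ with a negative exponent. Then $W$ is a polynomial in
the other $x_j$. Let $W_0$ be the result of setting those variables equal
to zero. This does not change the constant term of any power, so Lemma
\ref{period} holds for $W_0$. Now put
$$V=\frac{W_0^{2k}}{q_1\cdots q_k}\bigg|_{q_k=1}.$$
This is a Laurent polynomial in $r+k-1$ variables. The polynomial
$\CT_x(W_0^{2k\ell})$ is homogeneous of degree $k\ell$ in $q$. So the
constant term of $V^\ell$ is its coefficient of $(q_1\cdots q_k)^\ell$,
which is $(2k\ell)!/(\ell!)^{2k}$. Lemma \ref{vars} with $N=2k-1$ gives
$r+k-1\ge2k-1$. Hence $r\ge k$. \qed

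\section{Consequences of the main lemma}

To apply the main lemma, we need to know how an embedded polydisk restricts
the exponents in $W$. Suppose that $a_1>1$. Let $T\subset P(a)$ be the
product of the circles enclosing area $1$. These circles, oriented
counterclockwise, give a basis of $H_1(T)$. A disk in $P(a)$ with boundary
$v$ has area $\sum v_j$ and Maslov index $2\sum v_j$.

In the next lemma, $M$ is either the manifold of Section 2 or $\CP^n$ with
lines of area $n+1$. In both cases $\omega=c_1$ on $\pi_2(M)$. So if $P(a)$
embeds in $M$, then the image $L$ of $T$ is monotone, and the numbers
$m_\beta$ are defined as before.

\begin{lemma}\label{flux}
If $m_\beta\ne0$ and $v=v(\beta)$, then
$$1+\sum_j(y_j-1)v_j>0\qquad\text{for every }
y\in(0,a_1)\times\dots\times(0,a_n).$$
\end{lemma}

\proof We may assume that $y\ne(1,\dots,1)$. On the image of $P(a)$, away
from the coordinate hyperplanes, we use action-angle coordinates
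$I_j\in(0,a_j)$ and $\theta_j\in\R/\Z$. Then
$\omega=\sum dI_j\wedge d\theta_j$, and $L$ is given by $I=(1,\dots,1)$.
Choose affine coordinates $s_1,\dots,s_n$ on the box, with origin at
$(1,\dots,1)$, in which $y=(1,0,\dots,0)$. Then
$\omega=\sum ds_j\wedge\eta_j$, where the $\eta_j$ are constant
combinations of the $d\theta_j$ and
$$\eta_1=\sum_j(y_j-1)\,d\theta_j .$$

Write $s'=(s_2,\dots,s_n)$. For small $\delta>0$, the box contains
$[-\delta,1+2\delta]\times\{|s'|\le\delta\}$. Choose a function
$\chi=\chi_0(s_1)\rho(s')$ supported in this set, with
$$\chi_0(0)=\rho(0)=1,\qquad 0\le\rho\le1,\qquad
\chi_0'\ge-\frac1{1+\delta}.$$
Let $\omega'=\omega+d(\chi\eta_1)$, a closed form on $M$. By Stokes'
theorem, the integral of $\omega'$ over a disk in class $\beta$ is
$1+\sum(y_j-1)v_j$. So it suffices to find an almost complex structure
tamed by both $\omega$ and $\omega'$. Taming is an open condition, so we
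can then make it generic. Since $m_\beta\ne0$, there is a holomorphic disk
in class $\beta$, and its $\omega'$-area is positive.

For a tangent vector $X$, put $\sigma_j=ds_j(X)$ and $\tau_j=\eta_j(X)$.
Given a large number $A$, define $J$ near the support of $\chi$ by
$$(\sigma_1,\tau_1)\mapsto(-A\tau_1,\sigma_1/A),\qquad
(\sigma_j,\tau_j)\mapsto(-\tau_j,\sigma_j)\quad(j\ge2).$$
Extend it to an $\omega$-compatible structure on $M$. Off the support of
$\chi$ the two forms agree. On the support,
$$|X|^2:=\omega(X,JX)=\sigma_1^2/A+A\tau_1^2+\sum_{j\ge2}(\sigma_j^2+\tau_j^2),$$
and
$$\omega'(X,JX)=|X|^2+\frac{\partial\chi}{\partial s_1}
(\sigma_1^2/A+A\tau_1^2)
+\sum_{j\ge2}\frac{\partial\chi}{\partial s_j}
(\sigma_j\sigma_1/A+\tau_j\tau_1).$$
The first two terms add up to at least $\frac{\delta}{1+\delta}|X|^2$. The
last sum is at most $CA^{-1/2}|X|^2$ in absolute value, with $C$
independent of $A$. So $\omega'$ tames $J$ when $A$ is large. \endproof

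\vskip3pt
{\it Proof of Theorem \ref{main}.} Suppose that $P(a)$ embeds in $P(b)$ and
that $b_k<\min(a_k,2a_1)$. By restricting to a smaller polydisk, we may
assume that the image is bounded, while keeping this inequality. After
scaling,
$$b_k<2<\min(a_k,2a_1).$$
The image lies in $U=D(b_k)^k\times D(R)^{n-k}$ for some $R$. Since
$a_1>1$, we get a monotone torus $L\subset U\subset M$.

Let $j\ge k$, so that $a_j>2$. Apply Lemma \ref{flux} to the point $y$ with
$y_j=2$ and all other coordinates equal to $1$. It shows that $v_j(\beta)>-1$
whenever $m_\beta\ne0$. Since $v_j$ is an integer, $v_j(\beta)\ge0$. So
only the $k-1$ indices $j<k$ can have $v_j(\beta)<0$. This contradicts the
main lemma. \qed

\vskip5pt
{\it Proof of Corollary \ref{rigid}.} If $a_n\le2a_1$, then
$\min(a_k,2a_1)=a_k$ for all $k$. So Theorem \ref{main} gives one
direction, and the inclusion gives the other.

Suppose that $a_n>2a_1$. By symplectic folding \cite[Section 4.4]{S},
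$P(a_1,a_n)$ embeds in $P(c,c)$ for every $c>a_1+a_n/2$. We can choose such
a $c$ smaller than $a_n$. Then $P(a)$ embeds in the polydisk with areas
$c,c,a_2,\dots,a_{n-1}$. This polydisk has fewer factors of area at least
$a_n$ than $P(a)$ does. So when its areas are put in increasing order, some
$b_k$ is smaller than $a_k$. \qed

\vskip5pt
{\it Proof of Corollary \ref{cap}.} Theorem \ref{main} gives the lower
bound, and the inclusion gives $c_k\le a_k$. It remains to show that
$c_k\le2a_1$. Hind and Kerman \cite{HK}, refining Guth's construction,
showed that $P(1,S,S)$ embeds in $P(2+\delta,2+\delta,\infty)$ for all
finite $S$ and all $\delta>0$. We apply a scaled copy of this embedding to
the factors numbered $1$, $k$ and $k+1$, and we leave the others alone. The
factors numbered $2,\dots,k-1$ have area at most $2a_1$. So the target has
$k$ factors of area at most $(2+\delta)a_1$. \qed

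\vskip5pt
{\it Proof of the lower bound in Theorem \ref{ball}.} If $c\ge(n+1)a_1$,
there is nothing to prove. Otherwise, scale so that $c=n+1$ and $a_1>1$.
The ball is the complement of a hyperplane in $\CP^n$ with lines of area
$n+1$. So we get a monotone torus $L\subset\CP^n$. Let
$W=\sum m_\beta x^{v(\beta)}$ be its potential.

Tonkonog \cite[Theorem 1.1 and Corollary 1.2]{T} proved that the constant
terms of the powers of the potential are the same for all monotone
Lagrangian tori in a closed monotone symplectic manifold. The Clifford
torus in $\CP^n$ has potential $x_1+\dots+x_n+(x_1\cdots x_n)^{-1}$
\cite{CO}. Hence $V=W^{n+1}$ satisfies the hypothesis of Lemma \ref{vars}
with $N=n$. If $W$ were a polynomial in $x_n$, we could set $x_n=0$ without
changing the constant terms, and this would contradict the lemma. So there
is a class $\beta$ with $m_\beta\ne0$ and $v_n<0$.

In Lemma \ref{flux}, let $y_j\to0$ when $v_j>0$, and let $y_j\to a_j$ when
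$v_j<0$. We get
$$\sum_{v_j>0}v_j+\sum_{v_j<0}|v_j|(a_j-1)\le1.$$
The second sum is positive, so no $v_j$ is positive. Since $\beta$ has area
$1$, we have $\sum v_j\equiv1$ modulo $n+1$. Therefore $\sum|v_j|\ge n$.
Using $|v_n|\ge1$, we find that
$$(n-1)(a_1-1)+(a_n-1)\le1.$$
This says that $(n-1)a_1+a_n\le n+1=c$. \qed

\vskip5pt

The embedding in Theorem \ref{ball} lives in a neighborhood of a quadric
surface in $\CP^3$. We find it by degenerating a K\"ahler form to a toric
one, in the spirit of \cite{Bi,Kv}.

\vskip5pt
{\it Proof of the upper bound in Theorem \ref{ball}.} We scale so that
$c=2$. It suffices to embed $P(a_1,a_3,a_3)$ in $B^6(2)$ when $2a_1+a_3<2$.
For $A\ge0$, consider on $\C^3$ the forms
$\omega_A=\frac{i}{2\pi}\partial\bar\partial\phi_A$, where
$$\phi_A=\log\big[(1+|x|^2+|y|^2+|z|^2)^2+A|z-xy|^2\big].$$
The bracket is a sum of squared absolute values of polynomials that span
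all polynomials of degree at most two. So $\omega_A$ extends to a K\"ahler
form on $\CP^3$ for which lines have area $2$. The hyperplane at infinity
is symplectic for all these forms. By Moser's theorem and isotopy extension
for symplectic submanifolds, $(\C^3,\omega_A)$ is symplectomorphic to
$(\C^3,\omega_0)$, which is symplectomorphic to $B^6(2)$.

Change coordinates by $z=xy+A^{-1/2}w$. As $A\to\infty$, the functions
$\phi_A$ converge smoothly on compact sets to
$$\phi_\infty=\log\big[(1+|x|^2)^2(1+|y|^2)^2+|w|^2\big].$$
The corresponding form $\omega_\infty$ is K\"ahler, and it is invariant
under rotations of the three coordinates. Its moment map has components
$$\mu_w=\frac{|w|^2}{e^{\phi_\infty}},\qquad
\mu_x=2(1-\mu_w)\frac{|x|^2}{1+|x|^2},\qquad
\mu_y=2(1-\mu_w)\frac{|y|^2}{1+|y|^2}.$$
Rescale each coordinate, keeping its argument, so that $\pi$ times its
squared modulus is the corresponding component. This identifies
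$(\C^3,\omega_\infty)$ with the domain
$$\pi|w|^2<1,\qquad \pi|x|^2<2-2\pi|w|^2,\qquad\pi|y|^2<2-2\pi|w|^2$$
in standard $\C^3$. Since $2a_1+a_3<2$, this domain contains the closure of
$P(a_1,a_3,a_3)$.

Let $K\subset(\C^3,\omega_\infty)$ be the corresponding compact set. On a
bounded neighborhood of $K$, the form $\omega_A-\omega_\infty$ has a
primitive that tends smoothly to zero. So for large $A$, Moser's flow is
defined on $K$ up to time one, and it embeds $(K,\omega_\infty)$ in
$(\C^3,\omega_A)$. \qed

\section{Appendix: Constant terms and monodromy}

Here we prove Lemma \ref{vars}, following the idea of \cite{HKM}. We use
two classical results.

The first is the local monodromy theorem for open varieties, due to Deligne
\cite[Theorem 14.3]{Ka}. Let $X\to\C$ be a smooth morphism of complex
algebraic varieties. Outside a finite set, the groups $H_m(X_t;\C)$ form a
local system. If $\tau$ is its monodromy around a point of the finite set,
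then $(\tau^h-1)^{m+1}=0$ for some $h\ge1$.

The second is \cite[Proposition 3.3]{BH}. Put $\vartheta=s\,d/ds$. If none
of the numbers $\alpha_1,\dots,\alpha_m$ is an integer, then the
hypergeometric equation
\begin{equation}\label{hyp}
\vartheta^mF=s(\vartheta+\alpha_1)\cdots(\vartheta+\alpha_m)F
\end{equation}
has irreducible monodromy.

The equation (\ref{hyp}) has a regular singularity at $s=0$, and all its
exponents there vanish. So its monodromy around $0$ is unipotent. A
solution fixed by this monodromy is a power series, and the equation
determines such a series from its constant term. Hence the monodromy around
$0$ is a single Jordan block of size $m$.

\vskip5pt
{\it Proof of Lemma \ref{vars}.} Let $G(x,x')=V(x)V(x')$, a Laurent
polynomial in $2r$ variables. (Doubling the variables will absorb the extra
$1$ in the exponent of the monodromy theorem.) The generating function of
the constant terms of the powers of $G$ is
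$$F=\sum_{\ell\ge0}\bigg(\frac{((N+1)\ell)!}{(\ell!)^{N+1}}\bigg)^2t^\ell .$$
Put $s=(N+1)^{2N+2}t$. The ratio of the coefficients of $s^{\ell+1}$ and
$s^\ell$ is
$$\frac1{(\ell+1)^{2N}}\prod_{j=1}^N\Big(\ell+\frac j{N+1}\Big)^2 .$$
So $F$ solves (\ref{hyp}) with $m=2N$, where the parameters are the numbers
$j/(N+1)$ for $1\le j\le N$, each taken twice. By irreducibility, the
analytic continuations of $F$ span the whole solution space. The monodromy
around $t=0$ acts on this span by a unipotent Jordan block of size $2N$.

On the other hand, $F$ is a period. Let
$X_t=\{tG\ne1\}\subset(\C^*)^{2r}$. These varieties form a smooth family
over $\C$. Each carries the closed holomorphic form
$$\Omega_t=\frac1{(2\pi i)^{2r}}\,\frac1{1-tG}\,
\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_r}{x_r}\wedge
\frac{dx'_1}{x'_1}\wedge\dots\wedge\frac{dx'_r}{x'_r}.$$
For small $t$, the unit torus lies in $X_t$, and the integral of $\Omega_t$
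over it is $F(t)$. Away from finitely many values of $t$, integrating
$\Omega_t$ sends flat sections of $H_{2r}(X_t;\C)$ to holomorphic functions
of $t$. This linear map commutes with analytic continuation. So the span of
the continuations of $F$ is a quotient of a local subsystem of
$H_{2r}(X_t;\C)$.

By the monodromy theorem, the Jordan blocks at $t=0$ of such a subquotient
have size at most $2r+1$. Hence $2N\le2r+1$, and so $N\le r$. \qed

\end{document}
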